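\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\lambdahat}{\widehat{\lambda}_2}
\newcommand{\et}{\quad\mbox{and}\quad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
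\numberwithin{equation}{section}

\begin{document}

\title[Algebraic independence of extremal numbers]
{Algebraic independence of extremal numbers and Sturmian continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
The very singular points $(1,\xi,\xi^2)$ of Roy, Bugeaud--Laurent and Po\"els are obtained from Sturmian sequences of $2\times2$ matrices of bounded type. We determine the algebraic relations between the limits $\xi$ of such sequences, over any number field $K$ and at any place: limits in distinct orbits under $\GL(K)$ are algebraically independent. It follows that the characteristic Sturmian continued fractions of bounded type form an algebraically independent set. So does any family of pairwise inequivalent extremal numbers. The proof is a form of Mahler's method in which automorphisms of cubic surfaces replace monomial maps.

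\subsection*{Keywords}
Algebraic independence, extremal numbers, singular points, Sturmian continued fractions, Mahler's method, Fricke surfaces, difference fields.

\section{Introduction}

Let $\xi$ be a real number which is neither rational nor quadratic. Its uniform exponent $\lambdahat(\xi)$ is the supremum of the $\lambda$ for which the system
\begin{equation}\label{eq:unif}
 1\le |x_0|\le X,\qquad \max\{|x_0\xi-x_1|,\,|x_0\xi^2-x_2|\}\ll X^{-\lambda}
\end{equation}
is solvable in integers for all large $X$. The box principle gives $\lambdahat(\xi)\ge1/2$, and the point $(1,\xi,\xi^2)$ is called \emph{very singular} when this inequality is strict. Davenport and Schmidt \cite{DS} proved that $\lambdahat(\xi)\le1/\gamma$, with $\gamma=(1+\sqrt5)/2$. Roy \cite{R04} found that \eqref{eq:unif} holds with $\lambda=1/\gamma$ for a countably infinite set of numbers, which he named \emph{extremal}. An example is the continued fraction $[0;a,b,a,a,b,\dots]$ given by the Fibonacci word on two distinct positive integers $a,b$. Bugeaud and Laurent \cite{BL} obtained uncountably many very singular points by using other Sturmian words. Further families were constructed in \cite{R07} and \cite{Po}. All of these come from products of two matrices taken along a Sturmian word.

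Bel \cite{Be} extended Roy's result to the completions of a number field. From this, Po\"els and Roy \cite{PR} derived very singular points in higher dimension by extension of scalars. Their motivation was to find very singular points whose coordinates generate a field of transcendence degree one. This leads one to ask how many of the above numbers a field of given transcendence degree can contain. The set of extremal numbers is stable under $\GL(\bQ)$, which accounts for some algebraic relations. Any other relation between two of them would produce a curve with a point that is extremal in two essentially different ways.

The transcendence of each of these numbers follows from Schmidt's subspace theorem, as Allouche, Davison, Queff\'elec and Zamboni \cite{ADQZ} first showed for Sturmian continued fractions. That argument does not give algebraic independence. Mahler's method \cite{Ma} does give it for many numbers with a Sturmian expansion in an integer base \cite{LP,Mas}, and for certain continued fractions with rapidly growing terms \cite{NTT}. To our knowledge, no two specific numbers from the families above were known to be algebraically independent.

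We show here that all relations between these numbers come from homographies. The result holds over any number field and at any place. It implies that the numbers of Bugeaud and Laurent which give very singular points form an algebraically independent set. Together with a structure theorem of Po\"els \cite{Po}, it also yields a criterion for algebraic independence which involves only the exponent $\lambdahat$ and the action of $\GL(\bQ)$. We do not address the size of the uniform exponents on curves of higher degree.

\section{Notation and main results}

\subsection{Absolute values and homographies}
We fix a place $\ell$ of $\bQ$. We write $\bC_\ell$ for the completion of an algebraic closure of $\bQ_\ell$, and $|\ |$ for its absolute value. The field $\Qbar$ and all number fields are taken inside $\bC_\ell$. Every completion of a number field at a place above $\ell$ arises in this way. Invertible $2\times2$ matrices act on $\bP^1$ by homographies. If the eigenvalues of such a matrix have distinct absolute values, its \emph{attracting} fixed point is the one attached to the larger eigenvalue, and the other is \emph{repelling}. We denote by $h$ the absolute logarithmic Weil height.

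\subsection{Sturmian sequences}
Let $K$ be a number field.

\begin{definition}\label{def:sturm}
A \emph{Sturmian sequence} over $K$ is a sequence $(w_i)_{i\ge0}$ in $\GL(K)$ with the following properties.
\begin{itemize}
\item[(S1)] There is a bounded sequence of positive integers $(s_i)$ such that $w_{i+1}=w_i^{s_{i+1}}w_{i-1}$ for each $i\ge1$.
\item[(S2)] $\det(w_0w_1-w_1w_0)\neq0$.
\item[(S3)] $|\tr(w_i)^2/\det(w_i)|$ tends to infinity.
\end{itemize}
\end{definition}

We will see in Proposition \ref{prop:local} that the attracting fixed points of the matrices $w_i$ converge in $\bP^1(\bC_\ell)$. We call their limit the \emph{limit} of the sequence.

\subsection{Sturmian continued fractions}\label{ssec:cf}
Given distinct positive integers $a,b$ and a sequence of positive integers $(s_i)_{i\ge1}$, define words on $\{a,b\}$ by
\[
 m_0=b,\qquad m_1=b^{s_1-1}a,\qquad m_{i+1}=m_i^{s_{i+1}}m_{i-1}\quad(i\ge1).
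\]
They converge to a characteristic Sturmian word $m_\infty$. By \cite[Theorem 3.1]{BL}, the number $\xi=[0;m_\infty]$ satisfies $\lambdahat(\xi)>1/2$ exactly when $(s_i)$ is bounded. We denote by $\cB$ the set of real numbers obtained from all choices of $a$, $b$ and bounded $(s_i)$.

\subsection{Main results}

\begin{thmA}
Let $\xi_1,\dots,\xi_n$ be limits of Sturmian sequences over a number field $K$. If they lie in pairwise distinct orbits under $\GL(K)$, then they are elements of $\bC_\ell$ which are algebraically independent over $\bQ$.
\end{thmA}

The exponents $s_i$ may differ from one sequence to another, and they need not be periodic. For continued fractions, the hypothesis on orbits can be removed.

\begin{thmB}
The set $\cB$ is algebraically independent over $\bQ$.
\end{thmB}

Taking $\{a,b\}=\{1,2\}$ already gives an explicit algebraically independent set of badly approximable numbers with the cardinality of the continuum. The last result makes no reference to a construction.

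\begin{thmC}
There is a constant $\lambda_0<1/\gamma$ with the following property. Let $\xi_1,\dots,\xi_n$ be real numbers, neither rational nor quadratic, with $\lambdahat(\xi_j)>\lambda_0$ for each $j$. Then the transcendence degree of $\bQ(\xi_1,\dots,\xi_n)$ is the number of orbits under $\GL(\bQ)$ that they represent.
\end{thmC}

This applies to all extremal numbers. Thus a field of transcendence degree one meets at most one orbit of extremal numbers. For instance, if $\xi$ is extremal and $f\in\bQ(X)$ has degree at least $2$, then $f(\xi)$ is not extremal.

\subsection{Outline of the paper}
The commutator of two consecutive terms of a Sturmian sequence is constant up to inversion, and their traces lie on a cubic surface. For extremal numbers this was used by Roy in \cite{R11}. In sections \ref{sec:pairs} and \ref{sec:local} we describe such a pair of matrices by three coordinates. One of them tends to $\xi$ and the other two tend rapidly to zero. They obey recurrences which play the role of Mahler's functional equations.

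The main task is to show that, for $n$ inequivalent sequences, the resulting points are Zariski dense in affine space of dimension $3n$. For one extremal number in a special class, the relations between the approximations were determined by Roy and Villani \cite{RV}. Section \ref{sec:fricke} contains the geometric facts that we need. Section \ref{sec:diff} uses them to study invariant subvarieties of products, with difference fields as in the work of Medvedev and Scanlon \cite{MS} on polynomials in one variable. The density follows in section \ref{sec:dense}, where a Noetherian argument replaces periodicity.

Theorem A is proved in section \ref{sec:aux} with an auxiliary polynomial. The use of a non-periodic chain of transformations goes back to \cite{LP}, and we synchronize the $n$ sequences in the manner of \cite{AF}. Theorems B and C are deduced in section \ref{sec:BC}.

\section{Pairs of matrices with a given commutator}\label{sec:pairs}

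In this section, matrices have entries in an arbitrary field containing $\Qbar$.

\subsection{Traces and moves}
To a pair $(A,B)$ in $\SL$ we attach its \emph{triple} $(x,y,z)=(\tr A,\tr B,\tr AB)$ and its \emph{commutator} $C$, defined by $AB=BAC$. We use two classical facts (see \cite{Go}). First, the triple lies on the surface
\[
 S_\theta:\quad x^2+y^2+z^2-xyz=\theta,\qquad\text{where }\theta=\tr C+2.
\]
Second, two pairs over $\Qbar$ with the same triple are conjugate when $\theta\ne4$. Note that $\det(AB-BA)=\det(C-I)=4-\theta$.

We define two invertible \emph{moves}
\[
 \sL(A,B)=(A,AB)\et \sR(A,B)=(BA,B).
\]
They preserve the commutator, and they act on triples by
\[
 \sL(x,y,z)=(x,z,xz-y)\et\sR(x,y,z)=(z,y,yz-x).
\]
A \emph{Vieta involution} replaces one coordinate by the product of the other two minus that coordinate. Let $\Gamma_0$ be the finite group generated by the permutations of the coordinates and the changes of two signs. It permutes the three Vieta involutions by conjugation. Together they generate a group $\Gamma$, which preserves each $S_\theta$ and contains $\sL$ and $\sR$.

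\subsection{Coordinates}
We say that $C\in\SL(\Qbar)$ is \emph{normal} if
\[
 C=\begin{pmatrix}\lambda&\mu\\0&\lambda^{-1}\end{pmatrix}
\]
with either $\lambda\ne\pm1$ and $\mu=0$, or $\lambda=-1$ and $\mu\neq0$. Every $C\ne-I$ with $\tr C\neq2$ is conjugate to a normal matrix. For normal $C$ we put
\[
 \nu=\lambda\mu/(\lambda-1)\et \phi(X)=(1+\lambda)X+\nu .
\]
Let $A=(a_{ij})$ and $B=(b_{ij})$ have commutator $C$. Since $B^{-1}AB=AC$ and $A^{-1}BA=BC^{-1}$, we have $\tr AC=\tr A$ and $\tr BC^{-1}=\tr B$. This means that
\begin{equation}\label{eq:lin}
 a_{22}=\lambda a_{11}+\nu a_{21}\et \lambda b_{22}=b_{11}+\nu b_{21}.
\end{equation}
The second relation also holds for $AB$, as one sees by applying $\sL$.

We say that $(A,B)$ is \emph{regular} if none of $x^2,y^2,z^2$ is equal to $0$ or $\theta$. By \eqref{eq:lin}, if one of $A$, $B$, $AB$ is upper triangular, the square of its trace is $(1+\lambda)^2/\lambda=\theta$. So, for a regular pair, we may write the first columns of these three matrices as
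\[
 \alpha\binom a1,\qquad \beta\binom b1,\qquad \delta\binom c1\qquad(\alpha\beta\delta\neq0).
\]
Then \eqref{eq:lin} gives
\begin{equation}\label{eq:tr}
 x=\alpha\phi(a),\qquad \lambda y=\beta\phi(b),\qquad \lambda z=\delta\phi(c).
\end{equation}
In particular $\phi(c)\ne0$. We define the \emph{coordinates} of the pair to be
\[
 c,\qquad u=\frac{a-c}{\phi(c)},\qquad v=\frac{b-c}{\phi(c)}.
\]

\begin{lemma}\label{lem:coord}
Let $(A,B)$ be a regular pair with normal commutator $C$.
\begin{itemize}
\item[(i)] The entries of $A$ and $B$ are algebraic over $\Qbar(c,u,v)$.
\item[(ii)] We have $u=1/(\lambda\rho z)$ and $v=\rho/z$, where $\rho=\alpha/\beta$ satisfies
\[
 \rho\,\big(\lambda yz-(1+\lambda)x\big)=xz-(1+\lambda)y.
\]
\item[(iii)] Suppose that the image of $(A,B)$ under a move is regular. Its coordinates are given by $c'=c-\phi(c)\varepsilon$ and
\begin{align*}
 (u',v')&=\frac{(u+\varepsilon,\ \varepsilon)}{1-(1+\lambda)\varepsilon},
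 &\varepsilon&=\frac{uv}{1+\lambda u} &&\text{for $\sL$,}\\
 (u',v')&=\frac{(\varepsilon,\ v+\varepsilon)}{1-(1+\lambda)\varepsilon},
 &\varepsilon&=\frac{\lambda uv}{1+v} &&\text{for $\sR$.}
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:lin}, the homographies attached to $A$ and $B$ are
\begin{equation}\label{eq:hom}
 A(X)=a-\frac1{\alpha^2(X+\lambda a+\nu)},\qquad
 B(X)=b-\frac\lambda{\beta^2(\lambda X+b+\nu)}.
\end{equation}
Since $C$ fixes $\infty$, we have $A(b)=B(a)=c$. Thus $a,b,\alpha^2,\beta^2$ belong to $\Qbar(c,u,v)$. The second columns are determined by \eqref{eq:lin} and the determinants. This proves (i).

Let $\mathbf e=\binom10$. We have $\det(A\mathbf e,AB\mathbf e)=\beta$, $\det(B\mathbf e,BA\mathbf e)=\alpha$ and $AB\mathbf e=\lambda BA\mathbf e$. Hence $a-c=\beta/(\alpha\delta)$ and $b-c=\lambda\alpha/(\beta\delta)$. With \eqref{eq:tr}, this gives the formulas for $u$ and $v$, and then
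\[
 \frac xy=\lambda\rho\,\frac{1+(1+\lambda)u}{1+(1+\lambda)v}
  =\frac{\lambda\rho z+1+\lambda}{z+(1+\lambda)\rho}.
\]
This proves (ii).

The move $\sL$ replaces $(a,b,c)$ by $(a,c,A(c))$, and $\sR$ replaces it by $(c,b,B(c))$. From \eqref{eq:hom} and $A(b)=B(a)=c$ we get
\[
 A(c)=c-\frac{(a-c)(b-c)}{c+\lambda a+\nu},\qquad
 B(c)=c-\frac{\lambda(a-c)(b-c)}{\lambda c+b+\nu}.
\]
The denominators are $\phi(c)(1+\lambda u)$ and $\phi(c)(1+v)$. So $c'=c-\phi(c)\varepsilon$ and $\phi(c')=\phi(c)(1-(1+\lambda)\varepsilon)$, which yields (iii).
\end{proof}

\section{Local estimates}\label{sec:local}

Let $(w_i)$ be a Sturmian sequence, and let $s$ be an integer bounding its exponents $s_i$. We rescale $w_0$ and $w_1$ so that the sequence lies in $\SL(\Qbar)$. Starting from $(w_1,w_0)$, we apply $s_2$ times the move $\sL$, then $s_3$ times the move $\sR$, and so on. We obtain a sequence of pairs $(A_k,B_k)_{k\ge0}$ which passes through $(w_1,w_2)$, $(w_3,w_2)$, $(w_3,w_4)$, etc. We call it the \emph{chain} of $(w_i)$, and we write $t_k=(x_k,y_k,z_k)$ for its triples. Its commutator $C$ is constant. We have $\theta\ne4$ by (S2), and $C\neq-I$ because $\tr A_kC=\tr A_k$ is not always zero.

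\subsection{Growth of the traces}
Put $H=8+|\theta|$. We say that a point $(x,y,z)$ of $S_\theta(\bC_\ell)$ is \emph{high} if
\[
 |x|\ge H,\qquad |y|\ge H\et |z-xy|\le|xy|/4.
\]
Then $|z|\ge3|xy|/4>\max\{|x|,|y|\}$, and the images of this point under $\sL$ and $\sR$ are high. A pair with a high triple is regular.

\begin{lemma}\label{lem:high}
The triple $t_k$ is high for each large enough $k$.
\end{lemma}

\begin{proof}
It suffices to find one high triple. On $S_\theta$ we have $z(xy-z)=x^2+y^2-\theta$. When $|x|,|y|\ge H$, this has absolute value at most $|xy|^2/16$, so one of $(x,y,z)$ and $(x,y,xy-z)$ is high. Thus, if no $t_k$ is high, the triple of $(w_i^{-1},w_{i+1})$ is high for each large $i$. Applying $s_{i+1}$ times $\sL$ to this pair gives $(w_i^{-1},w_{i-1})$. So $|\tr w_{i-1}|>|\tr w_{i+1}|$ for each large $i$, against (S3).
\end{proof}

After deleting its first terms and conjugating it over $\Qbar$, we may assume that all triples of the chain are high and that $C$ is normal. We then say that the chain is \emph{normalized}. Let $q_k$ be the sum of the lengths of $A_k$ and $B_k$ as words in $A_0,B_0$. No move occurs more than $s$ times in a row, so neither length exceeds $s+1$ times the other. Thus both are at least $\kappa q_k$, where $\kappa=1/(s+2)$. Since $|z_k|/2\ge(|x_k|/2)(|y_k|/2)$, we obtain
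\begin{equation}\label{eq:growth}
 \min\{|x_k|,|y_k|\}\ge e^{\kappa q_k}\et (1+\kappa)q_k\le q_{k+1}\le2q_k .
\end{equation}

\subsection{Convergence}

\begin{proposition}\label{prop:local}
Let $(c_k,u_k,v_k)$ be the coordinates of a normalized chain with entries in a number field $K$. Then $c_k$ converges to some $\xi\in\bC_\ell$, and the following hold.
\begin{itemize}
\item[(i)] We have $|u_k|,|v_k|,|c_k-\xi|\ll e^{-\kappa q_k}$ and $h(c_k),h(u_k),h(v_k)\ll q_k$.
\item[(ii)] The attracting fixed points of $A_k$ and $B_k$ tend to $\xi$. Their repelling fixed points tend respectively to $(C-I)(\xi)$ and $(C^{-1}-I)(\xi)$.
\item[(iii)] For each word $W$ of length $r\ge1$ in $\sL,\sR$, there is a function $G_W\in K(U,V)$, regular at the origin, such that
\[
 c_k=c_{k+r}+\phi(c_{k+r})\,G_W(u_k,v_k)
\]
for each large $k$ at which the next $r$ moves are given by $W$.
\end{itemize}
\end{proposition}

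\begin{proof}
Lemma \ref{lem:coord} (ii) gives $\rho_k\sim x_k/(\lambda y_k)$. Thus $|u_k|\asymp|x_k|^{-2}$ and $|v_k|\asymp|y_k|^{-2}$. By \eqref{eq:growth}, these numbers and the numbers $\varepsilon_k$ of Lemma \ref{lem:coord} (iii) are $O(e^{-\kappa q_k})$. As $\phi(c_{k+1})=\phi(c_k)(1-(1+\lambda)\varepsilon_k)$, the sequence $\phi(c_k)$ is bounded, and so $|c_{k+1}-c_k|\ll e^{-\kappa q_k}$. The entries of $A_k$ and $B_k$ have height $O(q_k)$, and the coordinates are fixed rational functions of them. This proves the convergence and (i).

It follows that $a_k$ and $b_k$ tend to $\xi$, and by \eqref{eq:tr} that $|\alpha_k|$ and $|\beta_k|$ tend to infinity. If $\tau_k$ is the larger eigenvalue of $A_k$, its attracting and repelling fixed points are
\[
 a_k-(\alpha_k\tau_k)^{-1}\et -\lambda a_k-\nu+(\alpha_k\tau_k)^{-1}.
\]
They tend to $\xi$ and to $-\lambda\xi-\nu=(C-I)(\xi)$. In the same way, those of $B_k$ tend to $\xi$ and to $-(\xi+\nu)/\lambda=(C^{-1}-I)(\xi)$.

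For $r=1$, assertion (iii) holds with $G_W=\varepsilon/(1-(1+\lambda)\varepsilon)$. The map $(u,v)\mapsto(u',v')$ is regular at the origin and fixes it. Moreover, the composite of two maps $X\mapsto X+\phi(X)G_i$ $(i=1,2)$ has the same form, with $G=G_1+G_2+(1+\lambda)G_1G_2$. So (iii) follows by induction on $r$.
\end{proof}

\subsection{Equivalent chains}\label{ssec:equiv}
Exchanging the two matrices in each pair of a chain interchanges the moves $\sL$ and $\sR$. We call two chains \emph{equivalent} if, after deleting finitely many initial terms from each and possibly making this exchange in one of them, they use the same moves and their initial pairs are conjugate in $\PGL(\Qbar)$.

The conjugating element $g$ then maps one limit to the other. We may assume that the initial traces are non-zero. As $\theta\neq4$, the initial pairs then have trivial centralizer in $\PGL(\Qbar)$, so $g$ is unique. If both Sturmian sequences are over $K$, it is therefore fixed by the Galois group of $\Qbar/K$. So, in that case, \emph{the two limits lie in the same orbit under $\GL(K)$.}

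The next lemma uses the usual descent in the tree of Markoff triples (compare \cite{Bo}).

\begin{lemma}\label{lem:equiv}
Let $(t_k)$ and $(t'_k)$ be the triples of two chains, and let $\Theta\in\Gamma$. If $t'_{k'}=\Theta(t_k)$ for pairs of indices with $\min\{k,k'\}$ arbitrarily large, then the chains are equivalent.
\end{lemma}

\begin{proof}
The two values of $\theta$ agree, and we may assume that all triples are high. Write $\approx$ for equality modulo $\Gamma_0$. Consider a triple which is high modulo $\Gamma_0$. We call \emph{descent} the Vieta involution which changes its largest coordinate, and \emph{ascents} the two others. An ascent leads to a triple which is high modulo $\Gamma_0$ and whose largest coordinate is the new one. The descent leads from $t_{k+1}$ to $t_k$ modulo $\Gamma_0$.

Up to a factor in $\Gamma_0$ on the left, $\Theta$ is a product of $d$ Vieta involutions, no two consecutive ones being equal. Take $k,k'\ge d$ as in the statement and apply these involutions in turn to $t_k$. Once an ascent occurs, all later steps are ascents. So there are $i$ descents followed by $d-i$ ascents, and $t'_{k'-d+i}\approx t_{k-i}$. Descending further, we get $t'_{j+e}\approx t_j$ for $\max\{0,-e\}\le j\le k-i$, where $e=k'-k-d+2i$. In particular $t'_e\approx t_0$ or $t'_0\approx t_{-e}$. As the triples tend to infinity, this leaves finitely many values for $e$. For one of them, $t'_{j+e}\approx t_j$ for all large $j$.

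After deleting initial terms, we thus have $t'_j\approx t_j$ and $|x_j|\neq|y_j|$ for all $j\ge0$. After an exchange and changes of sign of the initial matrices, we have $t'_0=t_0$, so the initial pairs are conjugate. The smallest coordinates of $\sL(t_j)$ and $\sR(t_j)$ are $x_j$ and $y_j$, so $\sL(t_j)\not\approx\sR(t_j)$. By induction, the two chains use the same moves.
\end{proof}

\section{Geometry of the Fricke surfaces}\label{sec:fricke}

From now on, $\theta$ and $\theta'$ denote algebraic numbers different from $4$. The surface $S_\theta$ is then smooth, except at the origin when $\theta=0$. It is geometrically irreducible and normal.

\subsection{Orders of poles}
The following is an elementary case of the theory of Morgan and Shalen \cite{MoS}.

\begin{lemma}\label{lem:poles}
Let $F\supseteq\Qbar$ be a field with a valuation $\operatorname{ord}\colon F^*\to\bZ$ which is trivial on $\Qbar$, and put $p(f)=\max\{0,-\operatorname{ord}f\}$. For each $t=(x,y,z)\in S_\theta(F)$ there is a vector $(m,m')\in\bZ^2$, unique up to sign, such that
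\[
 (p(x),p(y),p(z))=(|m|,\,|m'|,\,|m+m'|).
\]
The vectors attached to $\sL(t)$ and $\sR(t)$ are $(m,m+m')$ and $(m+m',m')$.
\end{lemma}

\begin{proof}
The first assertion means that the largest of the three orders is the sum of the other two. We may assume that $p(z)\ge p(y)\ge p(x)$ and $p(z)>0$. If $p(z)>p(y)$, the equation of $S_\theta$ gives $\operatorname{ord}(xy)=\operatorname{ord}(z)$. Then both $x$ and $y$ have poles, and $p(z)=p(x)+p(y)$. If $p(z)=p(y)$, it gives $p(xyz)\le2p(z)$, so $p(x)=0$.

We claim that $z'=xy-z$ has $p(z')=|m-m'|$. Both $p(z)$ and $p(z')$ belong to $\{|m+m'|,|m-m'|\}$, which settles the case $mm'=0$. Otherwise, the relations $z+z'=xy$ and $zz'=x^2+y^2-\theta$ show that exactly one of them is $|m|+|m'|$, and the claim follows. Applied to $(x,z,y)$, whose vector is $(-m,m+m')$, it gives $p(xz-y)=|2m+m'|$. This is the assertion for $\sL$, and the one for $\sR$ is symmetric.
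\end{proof}

\subsection{Coverings}

\begin{lemma}\label{lem:pi1}
The complement of any finite set in the smooth locus of $S_\theta(\bC)$ is simply connected.
\end{lemma}

\begin{proof}
It suffices to treat the smooth locus $S^\circ$ itself. Let $S'$ be the part of $S^\circ$ where $x^2\neq4,\theta$. It is Zariski open, so $\pi_1(S')\to\pi_1(S^\circ)$ is onto. Writing locally $x=\tau+\tau^{-1}$, the equation becomes $(y-\tau z)(y-\tau^{-1}z)=\theta-x^2$. So $x$ makes $S'$ a locally trivial bundle with fibre $\bC^*$. Choose $\eta$ with $\eta^2=\theta-4$. The affine line $x\mapsto(x,2,x+\eta)$ lies in $S^\circ$ and gives a section of this bundle. Loops in this section are contractible in $S^\circ$. Hence $\pi_1(S^\circ)$ is generated by a loop around one end of a fibre.

In the coordinates $X=x/y$, $Z=z/y$, $T=1/y$, the projective closure of $S_\theta$ has equation $T(X^2+1+Z^2)-XZ=\theta T^3$. Along the connected curve $\Delta$ given by $X=T=0$, $Z\ne0$, it is smooth with local coordinates $Z,T$, and $S_\theta$ is the locus $T\neq0$. Each end of a fibre is a punctured disc transversal to $\Delta$, because $T$ is a local parameter on it. The same holds for the end of the affine line $y\mapsto(2,y,y+\eta)$, which lies in $S^\circ$. The loops around these ends are thus freely homotopic in $S^\circ$. The last one is contractible in that line, so $\pi_1(S^\circ)$ is trivial.
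\end{proof}

\subsection{The coordinate ring}
Let $\Omega\supseteq\Qbar$ be algebraically closed, and let $\cO=\Omega[x,y,z]$ be the coordinate ring of $S_\theta$. It is a free $\Omega[x]$-module with basis $y^i,\,y^iz$ $(i\ge0)$. The ring $\Omega(x)[y,z]$ is that of the smooth affine conic
\[
 Q(y,z):=y^2-xyz+z^2=\theta-x^2
\]
over $\Omega(x)$. In particular, $\Omega(x)$ is algebraically closed in the fraction field of $\cO$. As $x^2-4$ is not a square in $\Omega(x)$, this conic has a single place at infinity. Let $p$ be the order of pole at this place. Then $p(y)=p(z)=1$ and
\begin{equation}\label{eq:conic}
\begin{aligned}
 \{f\in\cO\,;\,p(f)=0\}&=\Omega[x],\\
 \{f\in\cO\,;\,p(f)\le1\}&=\Omega[x]\oplus\Omega[x]\,y\oplus\Omega[x]\,z.
\end{aligned}
\end{equation}
Moreover, the units of $\Omega(x)[y,z]$ belong to $\Omega(x)$.

The next result is a variant of the theorem of \`El'-Huti \cite{El} on the automorphisms of these surfaces.

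\begin{lemma}\label{lem:iso}
If the coordinates of a point $t'=(x',y',z')\in S_{\theta'}(\cO)$ generate $\cO$ as an $\Omega$-algebra, then $t'$ lies in the orbit of $(x,y,z)$ under $\Gamma$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:poles}, the moves act on the vector of $t'$ through generators of $\SL(\bZ)$. So we may assume that $p(x')=0$, that is $x'\in\Omega[x]$. Since $t'$ identifies $\cO$ with the coordinate ring of $S_{\theta'}$, the above remarks apply to $t'$ as well. They give $\Omega(x')=\Omega(x)$, so $x'$ has degree one in $x$. The two conics then have the same ring and the same place at infinity. By \eqref{eq:conic}, we get $(y',z')=M(y,z)+\mathbf b$ with $M\in\GL(\Omega[x])$ and $\mathbf b\in\Omega[x]^2$.

This substitution transforms the equation $Q'(y',z')=\theta'-x'^2$ into a multiple of the equation $Q(y,z)=\theta-x^2$, by a factor $\eta\in\Omega(x)^*$. The linear terms give $\mathbf b=0$. The quadratic terms give $Q'\circ M=\eta Q$, and $\eta\in\Omega^*$ because both forms are primitive over $\Omega[x]$. Comparing discriminants, we find that $x'^2-4$ is a constant multiple of $x^2-4$, so $x'=\pm x$. The constant terms then give $\eta=1$. After a change of two signs, $x'=x$ and $M$ preserves $Q$.

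Write $x=\tau+\tau^{-1}$, so that $Q=(y-\tau z)(y-\tau^{-1}z)$. Exchanging $y'$ and $z'$ if necessary, we have $y'-\tau z'=f(\tau)(y-\tau z)$ with $f\in\Omega[\tau,\tau^{-1}]$ and $f(\tau)f(\tau^{-1})=1$. Thus $f=\pm\tau^i$ for some $i\in\bZ$. The conclusion follows since $\sL$ multiplies $y-\tau z$ by $\tau$.
\end{proof}

\begin{lemma}\label{lem:section}
There is no pair $(A,B)$ in $\SL(\cO)$ with triple $(x,y,z)$ whose commutator is a normal matrix $C\in\SL(\Qbar)$.
\end{lemma}

\begin{proof}
Suppose first that $\lambda=-1$. Then $\theta=0$, and we may evaluate the pair at the origin of $S_0$. There $A^2=B^2=(AB)^2=-I$, so $AB=-BA$ and $C=-I$, which is not normal.

Otherwise we have $\nu=0$, and \eqref{eq:lin} gives $a_{11}=x/(1+\lambda)$ and $a_{22}=\lambda a_{11}$. So $a_{12}a_{21}=x^2/\theta-1$. Hence $a_{12}$ and $a_{21}$ are units of $\Omega(x)[y,z]$, and $A$ has entries in $\Omega[x]$. Likewise $B$ has entries in $\Omega[y]$. Then $z=\tr AB\in\Omega[x,y]$, which is false.
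\end{proof}

\section{Difference fields}\label{sec:diff}

Let $\cF$ be a countable field containing $\Qbar$, and let $\sigma$ be an automorphism of $\cF$ over $\Qbar$. A subring is \emph{stable} if it contains $\Qbar$ and if $\sigma$ maps it onto itself. We call \emph{hyperbolic} a product of moves in which both $\sL$ and $\sR$ occur. A \emph{trace point} is a point $t\in S_\theta(\cF)$, for some $\theta$, such that $\sigma(t)=\Phi(t)$ with $\Phi$ hyperbolic. Then $\sigma^i(t)=\Phi^i(t)$ for each $i\ge1$. Since the moves are polynomial automorphisms, $E[t]$ is stable for each stable subfield $E$.

The first lemma is a relative form of the absence of invariant curves on $S_\theta$ (compare \cite{CL}).

\begin{lemma}\label{lem:curve}
Let $E$ be a stable subfield and $t$ a trace point. The transcendence degree of $E(t)$ over $E$ is $0$ or $2$.
\end{lemma}

\begin{proof}
Otherwise $E(t)$ is a function field in one variable over $E$, and $\sigma$ permutes its normalized valuations. So the largest order of a pole of a coordinate of $\sigma^i(t)=\Phi^i(t)$ is independent of $i$. Choose a valuation at which $t$ has a pole. The vector attached to $t$ by Lemma \ref{lem:poles} is non-zero, and $\Phi$ acts on it through a matrix of $\SL(\bZ)$ with positive entries. No eigenvalue of this matrix is a root of unity, so the orbit of the vector is unbounded. This is a contradiction.
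\end{proof}

We denote by $\overline E$ the algebraic closure of $E$ in a fixed algebraic closure of $\cF$.

\begin{lemma}\label{lem:cover}
Let $E$ be a stable subfield, and let $t$ be a trace point of transcendence degree $2$ over $E$. Let $\cR\subseteq\cF$ be a stable finitely generated $E[t]$-algebra which is algebraic over $E(t)$. Then $\cR\subseteq\overline E[t]$.
\end{lemma}

\begin{proof}
The ring $E[t]$ is the coordinate ring of $S_\theta$ over $E$. Let $U$ be the largest open subset of $\Spec E[t]$ over which $\Spec\cR$ is finite and \'etale. It is non-empty and invariant under $\sigma$. Suppose that its complement has a component of dimension one. The corresponding prime ideal $\mathfrak p$ is then fixed by some $\sigma^i$ with $i\ge1$. In the fraction field of $E[t]/\mathfrak p$, equipped with $\sigma^i$, the image of $t$ is a trace point of transcendence degree one over $E$. This contradicts Lemma \ref{lem:curve}. So the complement of $U$ is finite.

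As $\overline E$ embeds in $\bC$, Lemma \ref{lem:pi1} shows that the covering becomes trivial over the smooth part of $U_{\overline E}$. Each element of $\cR$ therefore belongs to $\overline E(t)$ and is regular outside a finite set. By normality, it belongs to $\overline E[t]$.
\end{proof}

\begin{proposition}\label{prop:product}
For $j=1,\dots,n$, let $(A_j,B_j)$ be a pair in $\SL(\cF)$ with normal commutator, such that $\sigma(A_j,B_j)=\Phi_j(A_j,B_j)$ with $\Phi_j$ hyperbolic. Suppose that none of their triples $t_1,\dots,t_n$ lies in $\Qbar^3$, and that these triples belong to distinct orbits under $\Gamma$. Then the pairs are regular and their $3n$ coordinates are algebraically independent over $\Qbar$.
\end{proposition}

\begin{proof}
Each $t_j$ is a trace point. By Lemma \ref{lem:curve}, it has transcendence degree $2$ over $\Qbar$, so the pairs are regular. Let $E_j$ be the field generated over $\Qbar$ by the entries of the first $j$ pairs. It is stable. By Lemma \ref{lem:coord} (i), it has transcendence degree at most $3$ over $E_{j-1}$, and it suffices to prove equality for each $j$.

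We first show, by induction on $j$, that $t_j$ has transcendence degree $2$ over $E_{j-1}$. If not, it is algebraic over $E_{j-1}$ by Lemma \ref{lem:curve}. Let $i$ be the least index such that $t_j$ is algebraic over $E_i$. Then $1\le i<j$, and both $t_i$ and $t_j$ have transcendence degree $2$ over $E=E_{i-1}$. As $E_i$ has transcendence degree at most one over the stable field $E(t_i)$, Lemma \ref{lem:curve} shows that $t_j$ is algebraic over $E(t_i)$. Then $t_i$ is also algebraic over $E(t_j)$. Applying Lemma \ref{lem:cover} twice to $E[t_i,t_j]$, we obtain $\overline E[t_i]=\overline E[t_j]$. By Lemma \ref{lem:iso}, the triples $t_i$ and $t_j$ lie in the same orbit under $\Gamma$, against the hypothesis.

Finally, suppose that $E_j$ is algebraic over $E_{j-1}(t_j)$. By Lemma \ref{lem:cover}, applied to the algebra generated over $E_{j-1}$ by the entries of $A_j$ and $B_j$, these entries belong to $\overline{E_{j-1}}[t_j]$. This contradicts Lemma \ref{lem:section}. So $E_j$ has transcendence degree $3$ over $E_{j-1}$.
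\end{proof}

\section{Zariski density}\label{sec:dense}

We fix $n$ normalized chains and add an index $j$ to the notation of section \ref{sec:local}. We use common values of $s$ and $\kappa$, and we put $\Lambda=2^{s+3}$. For $m\ge1$, let $k_j(m)$ be the least $k$ with $q_{j,k}\ge\Lambda^m$. By \eqref{eq:growth},
\begin{equation}\label{eq:sync}
 \Lambda^m\le q_{j,k_j(m)}<2\Lambda^m,
\end{equation}
and the differences $k_j(m+1)-k_j(m)$ are bounded and greater than $s$. Let $\mathbf P_m\in\SL(\Qbar)^{2n}$ be the point formed by the pair of index $k_j(m)$ of the $j$-th chain, for $j=1,\dots,n$. Let $\mathbf p_m\in\Qbar^{3n}$ be the point formed by the coordinates of these pairs.

\begin{proposition}\label{prop:dense}
If the chains are pairwise inequivalent, no non-zero polynomial over $\Qbar$ vanishes at $\mathbf p_m$ for all large $m$.
\end{proposition}

\begin{proof}
We have $\mathbf P_{m+1}=\Psi_m(\mathbf P_m)$, where $\Psi_m$ is an automorphism of the variety $\SL^{2n}$ which acts on each of the $n$ pairs by a hyperbolic product. Only finitely many distinct $\Psi_m$ occur.

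The Zariski closure of $\{\mathbf P_m\,;\,m\ge m_0\}$ decreases with $m_0$, so it is equal to a fixed set $Z$ for all large $m_0$. For any such $m_0$ and any irreducible component $Y$ of $Z$, the points $\mathbf P_m\in Y$ with $m\ge m_0$ are dense in $Y$. This remains true if we keep only the indices with $\Psi_m=\Psi$, for a suitable $\Psi$. Then $\Psi(Y)\subseteq Z$. If $Y$ has maximal dimension, $\Psi(Y)$ is again a component of maximal dimension. Iterating, we eventually meet the same component twice. So there are a component $Y$ and a non-empty product $\Phi$ of maps $\Psi_m$ with $\Phi(Y)=Y$.

Let $\cF=\Qbar(Y)$ and $\sigma(f)=f\circ\Phi$. The generic point of $Y$ consists of $n$ pairs with normal commutators, on which $\sigma$ acts by hyperbolic products. Their triples $t_j$ are not constant, because $Y$ contains infinitely many $\mathbf P_m$ and the traces tend to infinity. A relation $t_j=\Theta(t_i)$ with $i\neq j$ and $\Theta\in\Gamma$ would hold at all these points, which Lemma \ref{lem:equiv} excludes. By Proposition \ref{prop:product}, the $3n$ coordinates are algebraically independent functions on $Y$. The conclusion follows since the points $\mathbf P_m\in Y$ with $m$ large are dense in $Y$.
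\end{proof}

\section{The auxiliary polynomial}\label{sec:aux}

\begin{proposition}\label{prop:main}
The limits of pairwise inequivalent chains are algebraically independent over $\bQ$.
\end{proposition}

\begin{proof}
Conjugation changes each limit by a homography with algebraic coefficients. So we may assume that the chains are normalized, and we use the notation of section \ref{sec:dense}. Let $K$ be a number field containing all their entries. Suppose that their limits $\xi_1,\dots,\xi_n$ are a zero of a non-zero polynomial over $\bQ$ with partial degrees at most $d$.

For an integer $D>d$, let $\mathcal V_D$ be the set of values at $(\xi_1,\dots,\xi_n)$ of the polynomials over $K$ with partial degrees less than $D$. The multiples of the given relation vanish at this point, so
\[
 \dim_K\mathcal V_D\le D^n-(D-d)^n\le ndD^{n-1}.
\]
By Proposition \ref{prop:local} (i) and \eqref{eq:sync}, the sum of the heights of the coordinates of $\mathbf p_m$ is at most $\kappa'\Lambda^m$ for some constant $\kappa'$. We choose an integer $N$ with $\kappa N>\kappa'[K:\bQ]$, and we put
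\[
 D=ndN^{2n}+1\et M=ND.
\]
We also choose $r$ with $(1+\kappa)^r\ge M$.

Let $\mathbf W=(W_1,\dots,W_n)$ be an $n$-tuple of words of length $r$ in $\sL,\sR$. Let $G_j$ be the function attached to the $j$-th chain and to $W_j$ by Proposition \ref{prop:local} (iii). For a polynomial $F$ over $K$ in the $3n$ variables $X_j,U_j,V_j$, with partial degrees less than $D$, we denote by $F^*$ the rational function of the $U_j,V_j$ obtained by the substitutions
\[
 X_j=\xi_j+\phi_j(\xi_j)\,G_j(U_j,V_j)\qquad(1\le j\le n).
\]
It is regular at the origin. As each $\phi_j$ has degree at most one, the Taylor coefficients of $F^*$ belong to $\mathcal V_D$. The vanishing of those of total degree less than $M$ thus amounts to at most
\[
 M^{2n}\,ndD^{n-1}=ndN^{2n}D^{3n-1}<D^{3n}
\]
linear conditions over $K$ on the $D^{3n}$ coefficients of $F$. Let $F_{\mathbf W}$ be a non-zero solution.

Consider the large integers $m$ such that, for each $j$, the $r$ moves which follow the index $k_j(m)$ are given by $W_j$. We have $q_{j,k_j(m)+r}\ge M\Lambda^m$. By Proposition \ref{prop:local}, the coordinates $(c_j,u_j,v_j)$ of $\mathbf p_m$ therefore satisfy $|u_j|,|v_j|\ll\exp(-\kappa\Lambda^m)$ and
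\[
 \big|c_j-\xi_j-\phi_j(\xi_j)G_j(u_j,v_j)\big|\ll\exp(-\kappa M\Lambda^m),
\]
with implied constants independent of $m$. Since $F^*_{\mathbf W}$ vanishes to order at least $M$ at the origin, we deduce that
\[
 \log|F_{\mathbf W}(\mathbf p_m)|\le-\kappa ND\Lambda^m+O(1).
\]
On the other hand, $F_{\mathbf W}(\mathbf p_m)$ is an element of $K$ of height at most $\kappa'D\Lambda^m+O(1)$. If it is non-zero, Liouville's inequality gives
\[
 \log|F_{\mathbf W}(\mathbf p_m)|\ge-\kappa'[K:\bQ]D\Lambda^m-O(1).
\]
By the choice of $N$, it is zero once $m$ is large enough. So the product of the finitely many polynomials $F_{\mathbf W}$ vanishes at $\mathbf p_m$ for all large $m$. This contradicts Proposition \ref{prop:dense}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem A}]
By section \ref{ssec:equiv}, the chains of the $n$ sequences are pairwise inequivalent. So Proposition \ref{prop:main} applies.
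\end{proof}

\section{Proofs of Theorems B and C}\label{sec:BC}

In this section, $\ell$ is the archimedean place.

\begin{proof}[\textbf{Proof of Theorem B}]
To a positive integer $a$ we attach $M_a=\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$, and to a word the corresponding product. The matrix $P=(p_{ij})$ of a non-empty word has determinant $\pm1$ and distinct eigenvalues. Its entries are non-negative, with $p_{12}\ge p_{22}$ and $p_{21}\ge1$. Hence
\begin{equation}\label{eq:incr}
 \tr(PM_a)=ap_{11}+p_{12}+p_{21}>\tr P>0.
\end{equation}
We also have $\det(M_aM_b-M_bM_a)=(a-b)^2$. So, for $\xi\in\cB$, the matrices of the words $m_i$ of section \ref{ssec:cf} form a Sturmian sequence, with limit $1/\xi$. We let its chain start at $(M_a,M_b)$, with $s_1-1$ additional moves $\sR$, and we do not rescale the matrices. The words that make up the chain converge to $m_\infty$.

By Proposition \ref{prop:main}, it suffices to show that two such chains define the same word when they are equivalent. After a possible exchange, there are indices $k,k'$ at which their pairs are conjugate in $\PGL(\Qbar)$ and from which their moves agree. Choose them with $k+k'$ minimal. Corresponding matrices in these pairs have the same trace, since the traces are positive and the determinants are $\pm1$.

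By \eqref{eq:incr}, the move which led to a non-initial pair $(A,B)$ is $\sL$ if $\tr B>\tr A$, and $\sR$ otherwise. If $k$ and $k'$ were both positive, we could thus undo the same move in both chains, against minimality. So one of the two pairs is initial. For an initial pair, $A^{-1}B$ is unipotent. For any other pair, $A^{-1}B$ or its inverse is the matrix of a non-empty word, so it has distinct eigenvalues. Hence $k=k'=0$. The traces then show that the initial letters agree, and so the two infinite words are equal.
\end{proof}

For Theorem C we use the following result, which is \cite[Corollary 1.5 and Definition 1.2]{Po}. It is stated there in terms of the exponent $\widehat\omega_2(\xi)$, equal to $1/(1-\lambdahat(\xi))$ by Jarn\'{\i}k's identity. Norms of matrices and polynomials are maximum norms.

\begin{theorem}[Po\"els]\label{thm:poels}
There is a constant $\lambda_0<1/\gamma$ with the following property. Let $\xi$ be real, neither rational nor quadratic, with $\lambdahat(\xi)>\lambda_0$. Then there are non-singular integer matrices $w_i$, with $w_{i+1}=w_iw_{i-1}$ and $\det(w_0w_1-w_1w_0)\ne0$, such that
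\begin{itemize}
\item[(i)] $\|w_i^{e+1}w_{i-1}\|\gg\|w_i\|\,\|w_i^ew_{i-1}\|$ for $e=0,1$;
\item[(ii)] $P_i(\xi)/\|P_i\|$ tends to $0$;
\item[(iii)] $|\det\widetilde w_i|\le\|\widetilde w_i\|^{1/\gamma^2+o(1)}$.
\end{itemize}
Here $\widetilde w_i=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is the quotient of $w_i$ by the greatest common divisor of its entries, and $P_i=bX^2+(a-d)X-c$.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem C}]
Let $\xi$ and $(w_i)$ be as in Theorem \ref{thm:poels}. By Theorem A, it suffices to show that $(w_i)$ is a Sturmian sequence over $\bQ$ whose limit lies in the orbit of $\xi$ under $\GL(\bQ)$.

Consecutive terms of the sequence do not commute, so no $P_i$ is zero. As $\xi$ is not algebraic of degree at most $2$, condition (ii) implies that $\|P_i\|$ tends to infinity, and so does $\|\widetilde w_i\|$. We now rescale the sequence to determinant one. By (iii), $\|w_i\|$ then tends to infinity. The identity $w_i^2w_{i-1}=\tr(w_i)\,w_iw_{i-1}-w_{i-1}$ together with (i) gives $|\tr w_i|\gg\|w_i\|$ for large $i$. So (S3) holds.

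Let $\eta$ be the limit of the sequence and let $C\in\SL(\bQ)$ be its commutator. The fixed points of $w_i$ are the inverses of the roots of $P_i$ in $\bP^1(\bC)$. By (ii), the point $1/\xi$ is an accumulation point of them. By Proposition \ref{prop:local} (ii), it is thus one of $\eta$, $(C-I)(\eta)$ and $(C^{-1}-I)(\eta)$. As $C^{\pm1}-I\in\GL(\bQ)$, the proof is complete.
\end{proof}

The same argument applies to the class $\mathrm{Sturm}(\mathbf s)$ of \cite[Definition 1.2]{Po} for any bounded sequence $\mathbf s$. So the conclusion of Theorem C holds for any finite subset of the union of these classes. The boundedness of the exponents is needed for \eqref{eq:growth} and for the finiteness of the set of maps $\Psi_m$. We do not know whether Theorems A and B remain true without it.

\end{document}
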